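\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qu}{\overline q}
\newcommand{\ql}{\underline q}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{\bf Bistable and multistable fronts in periodic media:\\ homogenization at every period and realization of monotone circuits}
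\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove homogenization in the hyperbolic scaling for periodic reaction--diffusion--advection equations in any dimension. Apart from smoothness and ellipticity, the only hypothesis is that the equilibria $0$ and $1$ are not linearly unstable. Every locally bistable reaction is covered, at every period. Pulsating fronts from $1$ to $0$ need not exist, speeds may vanish or change sign, and the intermediate steady states may be degenerate, unordered and infinite in number. The limit takes values in the set of weakly stable periodic steady states. It exists for every convex initial set, and for all but countably many superlevel sets of any continuous function. As consequences, planar data have an asymptotic speed profile in every direction, and all invading solutions with compactly supported data below $1$ have one and the same asymptotic shape. Conversely, every periodic monotone Boolean circuit is realized by a locally bistable equation in $\R^3$ with constant diffusion and no advection. This gives a solution with compactly supported data that spreads at a linear rate but has no spreading speed, so the invasion hypothesis cannot be removed.
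\end{abstract}
\noindent\textbf{Keywords:} bistable front; periodic medium; homogenization; propagating terrace; spreading speed; monotone circuit.
\par\smallskip
\noindent\textbf{Mathematics Subject Classification:} 35K57, 35B27, 35B40, 35C07.

\section{Introduction}

This paper concerns the motion, over long times and large distances, of interfaces between the equilibria $1$ and $0$ of
\begin{equation}\label{pde}
u_t=\A u+f(x,u),\qquad \A u=\operatorname{div}(a(x)\nabla u)+b(x)\cdot\nabla u,\qquad x\in\R^N,\quad N\geq1 .
\end{equation}
The coefficients are $\Z^N$-periodic. Their size is unrestricted, so every period is included by rescaling. A \emph{pulsating front} is a solution $W(x\cdot e-ct,x)$, with $W$ periodic in its second argument, that connects two periodic steady states. The reaction is \emph{locally bistable} if $f_u(x,0)<0$, $f_u(x,1)<0$, and each $f(x,\cdot)$ has exactly one zero in $(0,1)$. The homogenization problem asks whether $u^\eps(t/\eps,x/\eps)$ has a limiting behavior as $\eps\to0$, when the state $1$ initially occupies a region $\eps^{-1}\Omega$.

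The homogeneous theory goes back to Fife and McLeod \cite{FM} and to Aronson and Weinberger \cite{AW}. In periodic media, G\"artner and Freidlin \cite{GF} found the asymptotic shape for KPP reactions. Their formula was extended to other reactions by Weinberger \cite{Wei} and Rossi \cite{Ros}; see also \cite{BH,GHR}. Homogenization theorems for KPP, monostable and ignition reactions can be found in \cite{MS,AG,LZ}. For bistable reactions, Barles and Souganidis \cite{BS} obtained a first-order geometric motion under the assumption that a smooth family of pulsating fronts connects $1$ to $0$ in all directions.

The existence of such fronts is known in perturbative situations, namely for nearly constant coefficients and in certain small- and large-period regimes \cite{Xin,DHZ,DX}. It is also known under hypotheses that exclude stable periodic states between $0$ and $1$ \cite{FZ,Duc,GR1}. Ding, Liang and Xu \cite{DLX} recently reduced one-dimensional front dynamics to a circle flow in the two extreme period regimes, and showed that every smooth circle flow occurs. At a general period, a description by a single front is not available. Zlato\v s \cite{Zla} constructed periodic locally bistable reactions that have no transition front.

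When intermediate stable states are present, an interface may split into a \emph{terrace} of fronts with different speeds. Terraces are well understood in one dimension and in homogeneous media \cite{DGM,GM,Pol,DM}, largely through zero-number arguments. In multidimensional periodic media without drift, Giletti and Rossi \cite{GR1} constructed planar terraces. They assumed finitely many stable periodic states, all linearly stable, together with an ordering condition and a counter-propagation condition. They also showed that the states appearing in a terrace can depend on the direction. In \cite{GR2} they studied the Cauchy problem for planar data and, under further hypotheses, for compactly supported data. Local bistability does not imply the assumptions on steady states made in these works.

We prove homogenization with no assumption on fronts or on intermediate states. At almost every macroscopic point $(t,x)$, the solution approaches a periodic steady state $q(t,x)$. Thus the effective unknown takes values in a partially ordered compact set $\Sc$, and a single initial interface may split into infinitely many.

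The proof does not construct terraces. We attach to a family of solutions an upper and a lower envelope with values in $\Sc$, and to each ordered pair $s<r$ in $\Sc$ one number $c^*(r,s,e)$ in each direction $e$. No state between $s$ and $r$ can advance into $s$ faster than $c^*$, and some such state does advance at each smaller speed. Together with a transport estimate near degenerate states, this alternative gives a comparison principle between the envelopes.

The envelopes are a variant of the half-relaxed limits of Barles and Perthame \cite{BP}. Doubling of variables \cite{CIL} and the bending of planar profiles \cite{BS} are borrowed from the theory of viscosity solutions. Our cell problem is a penalized form of the finite-cylinder problems in \cite{BH,Duc}, and the alternative above is in the spirit of Weinberger's recursion \cite{Wei}.

Our last result goes in the opposite direction, as do the realization theorems of \cite{DLX} and of Ding and Giletti \cite{DG}. We show that locally bistable equations in $\R^3$ simulate arbitrary periodic monotone circuits. Hence periodicity alone does not force an individual solution to have a spreading speed. Cairns \cite{Cai} used periodic circuits in this way for three-dimensional sandpiles, and Bou-Rabee \cite{Bou} gave examples of exploding sandpiles without a limit shape.

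\subsection{Standing hypotheses}

Let $a,b\in C^3(\T^N)$, with $a$ symmetric and positive definite. Let $f\in C^3(\T^N\times[0,1])$ satisfy $f(\cdot,0)=f(\cdot,1)=0$, and extend it to $\T^N\times\R$ with bounded derivatives up to order three. Solutions take values in $[0,1]$, and $S_t$ denotes the semiflow of \eqref{pde}.

Let $\E$ be the set of $\Z^N$-periodic steady states with values in $[0,1]$. For $r\in\E$ and $p\in\R^N$, define the principal eigenvalue $\lambda_r(p)$ and the periodic eigenfunction $\varphi_{r,p}$ by
\[
(\A+f_u(x,r))\bigl(e^{-p\cdot x}\varphi_{r,p}\bigr)=\lambda_r(p)\,e^{-p\cdot x}\varphi_{r,p},\qquad \min\varphi_{r,p}=1 .
\]
This eigenvalue is simple, hence analytic in $p$. The set of \emph{weakly stable states} and the drift velocities are
\[
\Sc=\{r\in\E:\lambda_r(0)\leq0\},\qquad V_r=\nabla\lambda_r(0).
\]

\begin{assumption}\label{ass}
The equilibria $0$ and $1$ belong to $\Sc$.
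\end{assumption}

This holds whenever $f_u(\cdot,0)\leq0$ and $f_u(\cdot,1)\leq0$. It therefore covers locally bistable, multistable, ignition and degenerate monostable reactions.

\subsection{Main results}

Call a constant $\alpha\in[0,1]$ \emph{low} if $S_t\alpha\to0$, and \emph{high} if $S_t\alpha\to1$. Thus $0$ is low and $1$ is high. For a locally bistable reaction, so are all nearby constants. A family of solutions $u^\eps$ is \emph{high on} an open set $\Omega$ if there is a high $\alpha$ such that, on each compact subset of $\Omega$, one has $u^\eps(0,x/\eps)\geq\alpha$ for small $\eps$. The term \emph{low on} is defined symmetrically. The family is \emph{prepared for} $\Omega$ if it is high on $\Omega$ and low on $\R^N\setminus\overline\Omega$.

We say that \emph{homogenization holds for} $\Omega$ if there is a Borel map $q:(0,\infty)\times\R^N\to\Sc$ such that, for almost every $P$ and every family prepared for $\Omega$,
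\begin{equation}\label{conv}
u^\eps(t,x)-q(P)(x)\longrightarrow0\qquad\text{as }\eps\to0\text{ and }\eps(t,x)\to P .
\end{equation}
In particular, $u^\eps(t/\eps,x/\eps)-q(t,x)(x/\eps)\to0$ in $L^1_{\rm loc}$.

\begin{theorem}[Homogenization]\label{thm:hom}
Let Assumption~\ref{ass} hold.
\begin{enumerate}
\item For every $g\in C(\R^N)$, homogenization holds for $\{g>\ell\}$ for all but countably many $\ell\in\R$.
\item Homogenization holds for every set $\{j<1\}$ with $j\geq0$ continuous and positively one-homogeneous, for every open convex set, and for the strict subgraph of every continuous function on $\R^{N-1}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The effective law consists of the local rules in Lemma~\ref{lem:transport} and Proposition~\ref{prop:law}. When $\Sc=\{0,1\}$, Proposition~\ref{prop:law} is the viscosity formulation of motion with normal velocity $c^*(1,0,n)$, whatever the sign of this function.

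Exceptional levels do occur. Take a homogeneous bistable equation in which $0$ invades $1$, and let $g=|x_1|$ and $\ell=0$. The data $1$ and $\mathbf 1_{\{|x_1|>\eps^{-1/2}\}}$ are both prepared for $\{g>0\}$, and their limits differ.
\end{remark}

The next two theorems concern a single solution. Convergence of states is understood in the uniform norm. A monotone map from an interval into $\Sc$ has at most countably many discontinuities, since $\Sc$ is compact and the mean value is strictly increasing on it.

\begin{theorem}[Planar speed profile]\label{thm:planar}
Let Assumption~\ref{ass} hold and let $|e|=1$. There is a nonincreasing map $R_e:\R\to\Sc$, equal to $1$ near $-\infty$ and to $0$ near $+\infty$, with the following property. Suppose that $u(0,x)$ is at least a high constant for $x\cdot e\ll0$ and at most a low constant for $x\cdot e\gg0$. Then, at every continuity point $c$ of $R_e$,
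\[
u(t,x)-R_e(c)(x)\longrightarrow0\qquad\text{as }t\to\infty\text{ and }x\cdot e/t\to c .
\]
\end{theorem}

We call a solution \emph{invading} if $u(0,\cdot)$ has compact support, $\sup u(0,\cdot)<1$, and $u(t,\cdot)\to1$ locally uniformly.

\begin{theorem}[Asymptotic shape]\label{thm:shape}
Let Assumption~\ref{ass} hold, and suppose that an invading solution exists. There are $\gamma>0$ and a map $Q:\R^N\to\Sc$ with the following properties.
\begin{enumerate}
\item $Q$ equals $1$ on $B_\gamma(0)$ and is nonincreasing along rays from the origin. For $r\in\Sc\setminus\{0\}$, the set $\{Q\geq r\}$ is compact and star-shaped about every point of $B_\gamma(0)$.
\item If $\theta\mapsto Q(\theta y)$ is continuous at $\theta=1$, then every invading solution satisfies
\[
u(t,x)-Q(y)(x)\longrightarrow0\qquad\text{as }t\to\infty\text{ and }x/t\to y .
\]
This applies to all but countably many $y$ on each ray.
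\end{enumerate}
\end{theorem}

\begin{remark}
These theorems locate interfaces up to distances $o(t)$. They do not describe the solution inside an interface. Linearly unstable end states, as for KPP reactions, are not treated.
\end{remark}

A \emph{periodic circuit} is a $\Z^3$-invariant directed graph on a set of \emph{gates} $I\times\Z^3$, with $I$ finite. Each gate has at most two inputs and two outputs. Gates are labeled \textsc{or} or \textsc{and} in an invariant way, and \textsc{and} gates have two inputs. Given times $t_g\in[0,\infty]$, let $\hat t_g$ be the minimum of the times of the inputs of $g$ for an \textsc{or} gate, and their maximum for an \textsc{and} gate. We put $\min\emptyset=\infty$.

\begin{theorem}[Realization of periodic circuits]\label{thm:circuit}
For every periodic circuit there are constants $L,\beta,C>0$, points $x_{(i,k)}=x_{(i,0)}+Lk$, and a smooth periodic locally bistable reaction $f$ such that
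\begin{equation}\label{pde3}
u_t=\Delta u+f(x/L,u),\qquad x\in\R^3,
\end{equation}
has the following property. For every finite set $\Sigma$ of gates there are a solution, with continuous compactly supported datum $0\leq u_0<1$, and times $t_g\in[0,\infty]$ such that:
\begin{enumerate}
\item $t_g=0$ for $g\in\Sigma$, and $\hat t_g+1\leq t_g\leq\hat t_g+C$ for $g\notin\Sigma$;
\item $u(t,x_g)\geq\beta$ for $t\geq t_g+2$;
\item $u(t,x)<\beta$ unless $|x-x_g|\leq C$ for some gate with $t_g\leq t$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Nonexistence of a spreading speed]\label{cor:nospeed}
There are a smooth locally bistable equation \eqref{pde3}, a solution with compactly supported datum $0\leq u_0<1$, and $\beta,C>0$ such that the radius
\[
\varrho(t,e)=\sup\Bigl\{\varrho\geq0:\max_{|x-\varrho e|\leq C}u(t,x)\geq\beta\Bigr\}
\]
satisfies, for all $e$ in a nonempty open subset of the unit sphere,
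\[
0<\liminf_{t\to\infty}\frac{\varrho(t,e)}{t}<\limsup_{t\to\infty}\frac{\varrho(t,e)}{t}<\infty .
\]
\end{corollary}

\subsection{Organization and conventions}

Section~\ref{sec:states} defines the envelopes and proves the transport estimates. Section~\ref{sec:law} derives the interface law. Section~\ref{sec:comparison} proves the comparison principle and Theorems~\ref{thm:hom}--\ref{thm:shape}. Section~\ref{sec:real}, which is independent of the others, proves Theorem~\ref{thm:circuit} and Corollary~\ref{cor:nospeed}.

Assumption~\ref{ass} is in force in Sections~\ref{sec:states}--\ref{sec:comparison}. Inequalities between states are pointwise on $\T^N$. Families may be indexed by any set of $\eps>0$ accumulating at $0$. An estimate on $u^\eps(t,x)$ holds \emph{near} a point $P\in(0,\infty)\times\R^N$ if it holds for all small $\eps$ whenever $\eps(t,x)$ lies in a fixed neighborhood of $P$. The substitution $u\mapsto1-u$ preserves our hypotheses. Each statement about upper bounds therefore has a mirror statement about lower bounds, and conversely. We use both.

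\section{Construction of the macroscopic states}\label{sec:states}

\subsection{Periodic steady states and linear estimates}

A \emph{periodic supersolution} is a function $\tau\in C^2(\T^N;[0,1])$ with $\A\tau+f(x,\tau)\leq0$. A state $r\in\E$ is \emph{stable from above} if it is a uniform limit of periodic supersolutions $\tau>r$. We do not require $\tau$ to be a strict supersolution.

\begin{lemma}[Order properties]\label{lem:order}
\leavevmode
\begin{enumerate}
\item The sets $\E$ and $\Sc$ are compact. Distinct ordered elements of $\E$ are strictly ordered.
\item A state that is stable from above belongs to $\Sc$.
\item Let $\tau$ be a periodic supersolution, or the minimum of two. Then $S_t\tau$ decreases to the largest element $\tau_\infty$ of $\E$ below $\tau$. If $\tau\notin\E$, then $S_t\tau>\tau_\infty$ for $t>0$, and $\tau_\infty$ is stable from above.
\item If some $\alpha>0$ is low, then $0$ is stable from above.
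\end{enumerate}
\end{lemma}

\begin{proof}
Items 1 and 3 follow from Schauder estimates, comparison and the strong maximum principle. In item 2, the positive function $z=\tau-r$ satisfies $(\A+f_u(x,r))z\leq C\|z\|_\infty z$. Hence $\lambda_r(0)\leq C\|z\|_\infty$, and we let $\tau\to r$.

For item 4, choose $T>0$ with $S_T\alpha\leq\alpha$, and put $\tau=\min_{0\leq t\leq T}S_t\alpha>0$. Since $S_{t+T}\alpha\leq S_t\alpha$, we have $S_h\tau\leq\min_{h\leq t\leq T+h}S_t\alpha\leq\tau$ for all $h\geq0$. The functions $S_h\tau$, $h>0$, are therefore positive periodic supersolutions. They tend to $0$ as $h\to\infty$.
\end{proof}

We record two linear facts. First, let $r\in\Sc$, $|e|=1$ and $c\neq V_r\cdot e$. Since $\lambda_r(\mu e)\leq\mu V_r\cdot e+O(\mu^2)$,
\begin{equation}\label{gap}
\lambda_r(\mu e)<c\mu\qquad\text{for all small $\mu\ne0$ having the sign of }c-V_r\cdot e .
\end{equation}
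Second, there is $\Gamma>0$ with the following property. Let $u$ be a solution and $\tau\geq0$ a bounded supersolution of \eqref{pde}. If $u\leq\tau$ at time $t_1$ on the cube $|x-x_1|_\infty\leq R$, then
\begin{equation}\label{finite}
u(t,x)\leq\tau(t,x)+\sum_{\nu}e^{\nu\cdot(x-x_1)+\Gamma(t-t_1)-R}\qquad(t\geq t_1).
\end{equation}
Here and below $\nu$ runs over the $2N$ signed coordinate vectors. Indeed, for large $\Gamma$ the sum is a supersolution of $z_t=\A z+\|f_u\|_\infty z$, and initially it is at least $1$ outside the cube.

\subsection{Upper and lower envelopes}

Fix a family $u^\eps$ and a point $P\in(0,\infty)\times\R^N$. Let $\omega(P)$ be the set of locally uniform limits of $u^{\eps_n}(t_n+\cdot,k_n+\cdot)$, where $k_n\in\Z^N$, $\eps_n\to0$ and $\eps_n(t_n,k_n)\to P$. This is a nonempty set of entire solutions. For a continuous periodic $\tau$, write $\omega(P)\leq\tau$ if all of them lie below $\tau$. Equivalently, $u^\eps\leq\tau+\delta$ near $P$ for every $\delta>0$.

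We call $r\in\Sc$ an \emph{upper state at $P$} if at least one of the following holds:
\begin{itemize}
\item[(a)] $u^\eps\leq r+O(\eps^2)$ near $P$;
\item[(b)] $r$ is stable from above and $\omega(P)\leq r$.
\end{itemize}
The rate in (a) is needed for states that repel from above. For such states, a deviation of order $\eps$ can grow to order one in a macroscopic time.

\begin{lemma}[The least upper state]\label{lem:envelope}
There is a least upper state $\qu(P)$ at $P$. For every $\delta>0$, the inequality $\qu\leq\qu(P)+\delta$ holds in a neighborhood of $P$.
\end{lemma}

\begin{proof}
Let $r_0$ have the least mean among the $r\in\E$ with $\omega(P)\leq r$. Suppose that $\tau$ is a periodic supersolution with $\omega(P)\leq\tau$. Since $\omega(P)$ consists of entire solutions, $\omega(P)\leq(\min\{\tau,r_0\})_\infty$. Minimality gives $r_0\leq\tau$. In particular, every upper state is at least $r_0$. If $r_0$ is an upper state, it is the least one.

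Otherwise $r_0\neq1$, and $r_0$ is not stable from above. The steady states $r>r_0$ then form a nonempty compact set. Let $r_1$ have the least mean among them. If $\tau>r_0$ is a periodic supersolution, then $(\min\{\tau,r_1\})_\infty\neq r_0$ by Lemma~\ref{lem:order}(3). This limit must equal $r_1$, so
\begin{equation}\label{r1}
r_1\leq\tau\qquad\text{for every periodic supersolution }\tau>r_0 .
\end{equation}
If $\lambda_{r_1}(0)>0$, then $\tau=r_1-\eta\varphi_{r_1,0}$ contradicts \eqref{r1} for small $\eta>0$. Hence $r_1\in\Sc$. It satisfies (a), because $\omega(P)\leq r_0<r_1$. By \eqref{r1} it is the least upper state.

Now put $r=\qu(P)$. If (a) holds, then $r$ is an upper state at all nearby points. If (b) holds, choose periodic supersolutions with $r<\tau'<\tau\leq r+\delta$. At nearby points we have $\omega\leq\tau'$, hence $r_0<\tau$, and hence $\qu\leq\tau$ by \eqref{r1}.
\end{proof}

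The mirror construction gives the largest lower state $\ql(P)$. We have $\ql(P)\leq\omega(P)\leq\qu(P)$, so \eqref{conv} holds wherever the two envelopes agree. Replacing $u^\eps(t,x)$ by $u^\eps(t+h/\eps,x+\lfloor z/\eps\rfloor)$ translates both envelopes by $(h,z)$.

Bounds on $\qu$ will be used in the following form. Let $s\in\Sc$, and suppose that $\qu\leq s$ on a compact set $K$. For every $\delta>0$ and all small $\eps$ there is a spatially periodic supersolution $\tau^\eps$ of \eqref{pde}, on any prescribed time interval $[0,T/\eps]$, such that
\begin{equation}\label{majorant}
s<\tau^\eps\leq s+\delta,\qquad u^\eps<\tau^\eps\ \text{ on }\eps^{-1}K .
\end{equation}
If $s$ is stable from above, we take a fixed periodic supersolution. If not, (a) holds with $r=s$ at every point of $K$, and we take
\[
\tau^\eps=s+C\eps^2e^{\eps t}\varphi_{s,0}
\]
with $C$ large. This is a supersolution for small $\eps$, since $\lambda_s(0)\leq0$, the time derivative has order $\eps^3$, and the nonlinear remainder is $O(\eps^4)$. We call these functions \emph{majorants of $s$}. By (a) and (b), they have the converse property
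\begin{equation}\label{converse}
u^\eps\leq\tau^\eps+O(\eps^2)\text{ near $P$, for every small }\delta\quad\Longrightarrow\quad\qu(P)\leq s .
\end{equation}
Their mirror images are called \emph{minorants}.

\subsection{Transport estimates}

For $P=(t,x)$ and $0<h<t$, define the cube
\[
K(P,V,\theta,h)=\{(t-h,y):|y-x+hV|_\infty\leq\theta h\}.
\]

\begin{lemma}[Domains of dependence]\label{lem:transport}
Let $P=(t,x)$.
\begin{enumerate}
\item If $u^\eps$ is low on a neighborhood of $\{|y-x|_\infty\leq2\Gamma t\}$, then $\qu(P)=0$.
\item If $s\in\Sc$ and $\qu\leq s$ on $K(P,0,2\Gamma,h)$, then $\qu(P)\leq s$.
\item Let $r\in\Sc$, $\qu(P)\leq r$ and $\theta>0$. There is $\delta>0$ such that, for each small $h$, the point $P$ has a neighborhood $O_h$ with the following property. If $s\in\Sc$, $\|s-r\|_\infty\leq\delta$ and $\qu\leq s$ on $K(P,V_r,\theta,h)$, then $\qu\leq s$ on $O_h$.
\end{enumerate}
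\end{lemma}

\begin{proof}
For item 1, apply \eqref{finite} with $\tau=S_t\alpha$, where $\alpha$ is the low constant. If $\alpha=0$, we obtain (a). If $\alpha>0$, we obtain (b), by Lemma~\ref{lem:order}(4). For item 2, apply \eqref{finite} to a majorant of $s$ and use \eqref{converse}.

For item 3, define the affine functions
\[
\ell_\nu(t',y)=\nu\cdot\bigl(y-x-(t'-t)V_r\bigr)+\tfrac\theta2(t'-t-h).
\]
Let $O_h$ be the open pyramid where $t'>t-h$ and all $\ell_\nu$ are negative. It contains $P$, has diameter $O(h)$, and has base $K(P,V_r,\theta,h)$. By \eqref{gap} we can fix $\mu>0$, and then $\delta>0$, so that
\[
\lambda_r(-\mu\nu)+\delta\|f_{uu}\|_\infty<\mu(\theta/2-\nu\cdot V_r)\qquad\text{for all }\nu .
\]
For small $h$ and $\eps$ we have $u^\eps\leq r+\delta$ on $\eps^{-1}O_h$. Let $\tau^\eps$ be a majorant of $s$ for the base. Wherever $z=u^\eps-\tau^\eps$ is positive, both $u^\eps$ and $\tau^\eps$ lie within $\delta$ of $r$. At such points
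\[
z_t\leq\A z+\bigl(f_u(\cdot,r)+\delta\|f_{uu}\|_\infty\bigr)z .
\]
The function $\sum_\nu e^{\mu\ell_\nu/\eps}\varphi_{r,-\mu\nu}$, with $\ell_\nu$ evaluated at the macroscopic point, is a positive supersolution of this inequality. It is at least $1$ on the lateral boundary. It therefore bounds $z$, and it is exponentially small near each point of $O_h$. Now use \eqref{converse}.
\end{proof}

\section{Dynamics of the interfaces}\label{sec:law}

Fix a unit vector $e$. Let $\A_e$ be obtained from $\A$ by replacing $\nabla$ with $\nabla_x+e\partial_\xi$. For $W\in C^2(\R\times\T^N)$, put
\[
\Pc_cW=-cW_\xi-\A_eW-f(x,W).
\]
This is the residual of $W(x\cdot e-ct,x)$ in \eqref{pde}. For $s<r$ in $\Sc$, an \emph{upper profile of speed $c$} is such a function with
\[
W_\xi<0,\qquad \Pc_cW\geq0,\qquad W(-\infty,\cdot)=r,\qquad W(+\infty,\cdot)=s,
\]
where the convergence to $r$ is exponential. Define, in $[-\infty,\infty]$,
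\begin{equation}\label{cstar}
c^*(r,s,e)=\inf\{c:\text{an upper profile of speed $c$ exists}\}.
\end{equation}
An open Euclidean ball $B\subset(0,\infty)\times\R^N$ has \emph{type $(e,c)$ at $P$} if $P\in\partial B$ and the outer normal at $P$ is a positive multiple of $(-c,e)$. At $P$, its time slices have outer normal $e$ and normal velocity $c$.

\begin{proposition}[The interface law]\label{prop:law}
Let $s<r$ in $\Sc$, and let $\ql,\qu$ be the envelopes of any family of solutions.
\begin{enumerate}
\item Let $c_1<c^*(r,s,e)$. If $\ql(P)\geq s$, and $\ql\geq r$ on a ball of type $(e,c_1)$ at $P$, then $\ql(P)\geq s'$ for some $s'\in\Sc$ with $s<s'\leq r$.
\item Let $c_2>c^*(r,s,e)$. If $\qu(P)\leq r$, and $\qu\leq s$ on a ball of type $(-e,-c_2)$ at $P$, then $\qu(P)\leq s$.
\end{enumerate}
\end{proposition}

\subsection{Curved barriers with degenerate end states}

The usual constant shift of a profile requires linearly stable end states. We use instead the exponential weights provided by \eqref{gap}.

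\begin{lemma}[From profiles to local inequalities]\label{lem:barrier}
Let $s<s'$ in $\Sc$, and let $W\in C^2(\R\times\T^N)$ satisfy
\[
W_\xi<0,\qquad\Pc_cW\leq0,\qquad W(-\infty,\cdot)=s',\qquad W(+\infty,\cdot)=s .
\]
If $c>V_s\cdot e$, assume also that the convergence to $s$ is exponential. Let $c_1<c$. If $\ql(P)\geq s$, and $\ql\geq s'$ on a ball $B$ of type $(e,c_1)$ at $P$, then $\ql(P)\geq s'$.
\end{lemma}

\begin{proof}
\emph{Step 1: a strict subsolution.}
Fix $c'\in(c_1,c)$ different from $V_s\cdot e$ and $V_{s'}\cdot e$. By \eqref{gap}, choose small $\mu_+,\mu_-\neq0$, having the signs of $c'-V_s\cdot e$ and $c'-V_{s'}\cdot e$ respectively, such that
\[
\lambda_s(\mu_+e)<c'\mu_+,\qquad \lambda_{s'}(\mu_-e)<c'\mu_-,\qquad\lambda_{s'}(2\mu_-e)<2c'\mu_- .
\]
If $\mu_+>0$, then $c>V_s\cdot e$. So in all cases we may assume that $W-s=o(e^{-\mu_+\xi})$ as $\xi\to+\infty$. Let $\psi\in C^2(\R\times\T^N)$ be positive, with
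\[
\psi=e^{-\mu_+\xi}\varphi_{s,\mu_+e}\quad(\xi\geq1),\qquad \psi=e^{-\mu_-\xi}\varphi_{s',\mu_-e}\quad(\xi\leq-1).
\]
For $\kappa>0$, put $Z=W-\kappa\psi$. For $\xi\geq1$,
\[
\Pc_{c'}Z\leq(c-c')W_\xi-\kappa\psi\bigl[c'\mu_+-\lambda_s(\mu_+e)-C(|W-s|+\kappa\psi)\bigr].
\]
The same bound holds for $\xi\leq-1$, with $(s',\mu_-)$ in place of $(s,\mu_+)$. On bounded intervals, $\Pc_{c'}Z\leq(c-c')W_\xi+O(\kappa)$. Hence there is $d>0$ such that, for all small $\kappa$,
\begin{equation}\label{strict}
\Pc_{c'}Z<0\qquad\text{wherever }\kappa\psi\leq d .
\end{equation}
For small $\kappa$ there is also $\xi_+>1$ with
\begin{equation}\label{right}
Z(\xi_+,\cdot)<s,\qquad\kappa\psi\leq d\ \text{ for }0\leq\xi\leq\xi_+ .
\end{equation}
If $\mu_+>0$, any sufficiently large $\xi_+$ will do. If $\mu_+<0$, define $\xi_+$ by $\kappa\max_x\psi(\xi_+,x)=d$. As $\kappa\to0$, we then have $\xi_+\to\infty$, while $\kappa\min_x\psi(\xi_+,x)$ is a positive constant.

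\medskip\noindent
\emph{Step 2: continuation to the left.}
We define a barrier $\widehat Z$ on $\{\xi\leq\xi_+\}$, distinguishing two cases.

Suppose first that $\mu_->0$. Define $\xi_-<-1$ by $\kappa\max_x\psi(\xi_-,x)=d$, and put
\[
\widehat Z(\xi,x)=\max\bigl\{Z(\zeta,x):\max\{\xi,\xi_-\}\leq\zeta\leq\xi_+\bigr\},\qquad\sigma_\kappa=\widehat Z(\xi_-,\cdot).
\]
Then $\sigma_\kappa<s'$, and $\sigma_\kappa\to s'$ uniformly as $\kappa\to0$. Meanwhile $s'-Z(\xi_\pm,\cdot)$ stays bounded away from zero. For small $\kappa$, the maximum defining $\sigma_\kappa$ is therefore attained only in $(\xi_-,\xi_+)$. By \eqref{strict}, $\sigma_\kappa$ is locally a supremum of subsolutions of \eqref{pde}. Thus $S_1\sigma_\kappa$ is a periodic subsolution with $\sigma_\kappa\leq S_1\sigma_\kappa<s'$. In this case, then, $s'$ is stable from below.

Suppose next that $\mu_-<0$. Let $\sigma^\eps$ be a minorant of $s'$, with $s'-\delta\leq\sigma^\eps<s'$, for the compact set $K$ of Step 3. For $\xi\leq\xi_1$, put
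\[
Y=\sigma^\eps-y,\qquad y=d_1e^{-2\mu_-(\xi-\xi_1)}\varphi_{s',2\mu_-e}.
\]
Let $g_1=2c'\mu_--\lambda_{s'}(2\mu_-e)>0$. With $\xi=x\cdot e-c't$, the residual of $Y$ in \eqref{pde} is at most $-y[g_1-C(d_1+\delta)]$. Fix $d_1$ so small that this is at most $-g_1y/2$ for all small $\delta$.

Choose $\xi_1<-1$, and then $\kappa$, so that $Z(\xi_1,\cdot)>s'-d_1$. Then $Z>Y$ at $\xi_1$. Since $y=o(\psi)$ as $\xi\to-\infty$, there is $\xi_-<\xi_1$ with $y<\kappa\psi/2$ at $\xi_-$. Then $Y>Z$ at $\xi_-$ for all small $\delta$. Define
\[
\widehat Z=Y\ \ (\xi\leq\xi_-),\qquad \widehat Z=\max\{Y,Z\}\ \ (\xi_-\leq\xi\leq\xi_1),\qquad\widehat Z=Z\ \ (\xi_1\leq\xi\leq\xi_+).
\]
The choices of $d_1,\xi_1,\kappa,\xi_\pm$ do not depend on $K$ or $\delta$.

\medskip\noindent
\emph{Step 3: bending and comparison.}
Write $P=(t_0,x_0)$, and set
\[
\Psi(t,x)=(x-x_0)\cdot e-c'(t-t_0)+M|x-x_0|^2 .
\]
Since $c'>c_1$, we can fix $M$ so large that all points other than $P$ of $\{\Psi\leq0,\ t\leq t_0\}$ that are close to $P$ lie in $B$. Let $D=(t_0-h,t_0+h')\times B_h(x_0)$. Take $h$ small, and then $h'$ small. The part $K$ of the parabolic boundary of $D$ on which $\Psi\leq2h'$ is then a compact subset of $B$.

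On $\eps^{-1}\overline D$, substitute $\xi=(\Psi(\eps t,\eps x)-h')/\eps$ into $\widehat Z$. We have $\xi_t=-c'$, $\nabla\xi=e+O(h)$ and $D^2\xi=O(\eps)$. The substitution changes the residual of $Z$ on $[\xi_-,\xi_+]$, and of its translates, by $O(h+\eps)$. It changes the residual of $Y$ by $O(h+\eps)y$. For small $h$ and $\eps$, all of these remain strict subsolutions.

Since $\ql(P)\geq s$, \eqref{right} allows us to assume also that $u^\eps>Z(\xi_+,x)$ throughout $\eps^{-1}\overline D$. On $\eps^{-1}K$ we have $u^\eps\geq s'-o(1)$, and in the second case also $u^\eps>\sigma^\eps$. Hence $u^\eps>\widehat Z$ on the parabolic boundary of $\eps^{-1}D\cap\{\xi<\xi_+\}$.

Consider a first point of contact in this region. There $\widehat Z$ is touched from below by $Y$, by $Z$, or by a translate of $Z$ evaluated at a point of $(\xi_-,\xi_+)$. A strict subsolution cannot touch a solution from below in this way. Thus $u^\eps>\widehat Z$ in the whole region.

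Near $P$ we have $\xi\leq-h'/(2\eps)$. In the first case this gives $\omega(P)\geq\sigma_\kappa$. Letting $\kappa\to0$, we obtain the mirror of (b). In the second case it gives $u^\eps\geq\sigma^\eps-O(\eps^2)$ near $P$, and the mirror of \eqref{converse} applies.
\end{proof}

\subsection{The penalized cell problem}

\begin{lemma}[Profiles below the critical speed]\label{lem:cell}
Let $s<r$ in $\Sc$, and let $c<c^*(r,s,e)$ with $c\neq0$. Assume that $c>V_s\cdot e$, or that $s$ is not a limit of larger elements of $\E$. Then there are $s'\in\Sc$ with $s<s'\leq r$ and a function $W$ satisfying the hypotheses on the profile in Lemma~\ref{lem:barrier}.
\end{lemma}

\begin{proof}
\emph{Step 1: solutions on slabs.}
Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For $n\geq1$ and a large constant $M$, consider
\begin{equation}\label{slab}
\Pc_cW=G_n(\xi,x,W):=M\chi(\xi)(r-W)-M\chi(n-\xi)(W-s).
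\end{equation}
With $\xi=x\cdot e-ct$, this is a parabolic equation on $\R\times\R^N$. It has the subsolution $s$ and the supersolution $r$. The solutions started from $s$ at times tending to $-\infty$ increase to the least entire solution between $s$ and $r$.

By minimality, this solution is invariant under $(t,x)\mapsto(t+k\cdot e/c,x+k)$ for $k\in\Z^N$. It therefore defines a solution $W_n$ of \eqref{slab} on $\R\times\T^N$. Since $G_n$ is nonincreasing in $\xi$ for $s\leq W\leq r$, comparison with translates gives $\partial_\xi W_n\leq0$. Schauder estimates for the solution and its time derivative bound $W_n$ in $C^{2,\alpha}$ for some $\alpha>0$, uniformly in $n$. For large $M$, the maximum principle on $\{\xi\leq-1\}$ and on $\{\xi\geq n+1\}$ gives
\begin{equation}\label{tails}
r-W_n\leq e^{\xi+1},\qquad W_n-s\leq e^{n+1-\xi}.
\end{equation}

We pass to subsequences without comment. For any limit $W$ of translates of the $W_n$, the function $-W_\xi\geq0$ is a supersolution of a linear parabolic equation. By the strong maximum principle and periodicity, either $W_\xi\equiv0$ or $W_\xi<0$ everywhere.

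\medskip\noindent
\emph{Step 2: extraction of a profile.}
The limit $W_\infty$ of $W_n$ satisfies $\Pc_cW_\infty\geq0$, and it tends exponentially to $r$ at $-\infty$. Its limit at $+\infty$ is a steady state $s^*\geq s$. There is no upper profile of speed $c$, so $s^*>s$.

Fix a small $\delta<\min(s^*-s)$, and choose $\xi_n$ with
\[
\max_x\,(W_n(\xi_n,x)-s(x))=\delta .
\]
Then $\xi_n\to\infty$, and $\xi_n\leq n+C$ by \eqref{tails}. The limit $W$ of $W_n(\xi_n+\cdot,\cdot)$ therefore satisfies $\Pc_cW\leq0$. Its limit $s'$ at $-\infty$ belongs to $\E$, and $s<s'\leq r$.

The limit of $W$ at $+\infty$ is a steady state between $s$ and $s+\delta$; when $n-\xi_n$ stays bounded, this follows from \eqref{tails}. If $s$ is not a limit of larger steady states, this limit equals $s$ for small $\delta$.

If $c>V_s\cdot e$, choose $\mu\in(0,1)$ as in \eqref{gap}, and take $\delta$ so small that $\delta\|f_{uu}\|_\infty<c\mu-\lambda_s(\mu e)$. The quotient $(W_n-s)/(e^{-\mu\xi}\varphi_{s,\mu e})$ then has no positive interior maximum in $\{\xi>\xi_n\}$. It tends to zero at $+\infty$ by \eqref{tails}. Hence $W-s\leq Ce^{-\mu\xi}$ for $\xi\geq0$.

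\medskip\noindent
\emph{Step 3: weak stability of $s'$.}
Suppose that $\lambda:=\lambda_{s'}(0)>0$. Then $s'<r$. Choose $0<d<\min(r-s')$ with $d\|f_{uu}\|_\infty<\lambda$. As in Lemma~\ref{lem:order}(2), there is no steady state $\tilde s$ with $s'<\tilde s\leq s'+d$.

Let $\zeta_n$ be the least $\zeta\geq0$ with $W_n(\zeta,\cdot)\leq s'+d$. Since $W\leq s'$, we have $\xi_n-\zeta_n\to\infty$. Fix $\ell$ so large that $W(-\ell,\cdot)>s'-d$ and $\xi_n-\ell\leq n$. For large $n$, on $J_n=[\zeta_n,\xi_n-\ell]\times\T^N$ we have $G_n=0$ and $|W_n-s'|\leq d$.

The function $z_n=-\partial_\xi W_n$ is positive. On $\{\xi=\xi_n-\ell\}$ it has a positive lower bound independent of $n$. The same is true on $\{\xi=\zeta_n\}$, because no limit of $W_n(\zeta_n+\cdot,\cdot)$ is independent of $\xi$. To see this, suppose first that $\zeta_n$ is bounded. The limit then tends to $r>s'+d$ at $-\infty$. Suppose next that $\zeta_n\to\infty$. A limit independent of $\xi$ would be a steady state $\tilde s\geq s'$ with $\max(\tilde s-s')=d$, which was excluded.

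Put $\varphi=\varphi_{s',0}$. At an interior point of $J_n$ where $z_n/\varphi$ attained its minimum $m>0$, we would have
\[
0\geq(-c\partial_\xi-\A_e)(z_n-m\varphi)=m\varphi\bigl(f_u(x,W_n)-f_u(x,s')+\lambda\bigr)>0 .
\]
Thus $z_n$ has a positive lower bound on all of $J_n$, independent of $n$. The lengths of the $J_n$ tend to infinity, and $0\leq W_n\leq1$. This contradiction proves that $s'\in\Sc$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:law}]
For item 2, choose an upper profile $W$ of speed $c<c_2$. Apply Lemma~\ref{lem:barrier} to the equation for $1-u$, with direction $-e$, speed $-c$, and profile $1-W(-\xi,x)$.

For item 1, choose $c\neq0$ with $c_1<c<c^*(r,s,e)$. If Lemma~\ref{lem:cell} applies, the conclusion follows from Lemma~\ref{lem:barrier}.

Otherwise $c_1<V_s\cdot e$, and there are steady states $s<s_1<s_2<r$ arbitrarily close to $s$. Either $s_1\in\Sc$, or $s_1+\eta\varphi_{s_1,0}$ is a strict subsolution below $s_2$ for small $\eta$. In the latter case it evolves to an element of $\Sc$, by Lemma~\ref{lem:order}. Hence there are $s'\in\Sc$ with $s<s'<r$ arbitrarily close to $s$. Since $c_1<V_s\cdot e$, the cube $K(P,V_s,\theta,h)$ lies in the given ball for small $\theta$ and $h$. The mirror of Lemma~\ref{lem:transport}(3), with reference state $s$, gives $\ql(P)\geq s'$.
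\end{proof}

\section{Comparison and convergence}\label{sec:comparison}

\subsection{The comparison principle}

We indicate by a subscript the family to which an envelope belongs.

\begin{proposition}[Comparison of envelopes]\label{prop:comparison}
Let $F$ be a closed subset of an open set $\Omega$. If $u^\eps$ is low on $\R^N\setminus F$ and $v^\eps$ is high on $\Omega$, then $\qu_u\leq\ql_v$ on $(0,\infty)\times\R^N$.
\end{proposition}

\begin{proof}
\emph{Step 1: an extremal pair.}
Replace $u^\eps(0,x)$ by zero for $|\eps x|>R$. By \eqref{finite}, for large $R$ this changes $u^\eps$ by $O(e^{-1/\eps})$ near a given point, and so it does not change $\qu_u$ there. We may therefore assume that $F$ is compact. Write $\qu=\qu_u$ and $\ql=\ql_v$.

Call a pair $P=(t,x)$, $P'=(t',x')$ \emph{bad} if $\qu(P)\not\leq\ql(P')$. By Lemma~\ref{lem:transport}(1) and its mirror, there is $t_*>0$ such that
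\[
|P-P'|\leq t_*,\quad\min\{t,t'\}\leq t_*\qquad\Longrightarrow\qquad\qu(P)=0\ \text{ or }\ \ql(P')=1 .
\]
Suppose that some pair with $P=P'$ is bad. For small $\eta>0$, the infimum $m$ of
\[
\Phi(P,P')=|P-P'|^2+\eta(t+t')
\]
over all bad pairs is less than $t_*^2$. Along a minimizing sequence of bad pairs $(P_n,P_n')$, both times are bounded and at least $t_*$. The sequence is bounded in space as well, because $\qu(P_n)\neq0$. Let $(P,P')$ be a subsequential limit, and put
\[
r=\qu(P),\qquad s=\ql(P').
\]
We have $\Phi(P,P')=m$, and no pair with $\Phi<m$ is bad. In particular, at positive times,
\begin{equation}\label{balls}
\qu\leq s\ \text{ on }B=\{\Phi(\cdot,P')<m\},\qquad \ql\geq r\ \text{ on }B'=\{\Phi(P,\cdot)<m\}.
\end{equation}

\medskip\noindent
\emph{Step 2: proof that $r\leq s$.}
Suppose first that $x=x'$. Since $\Phi_t+\Phi_{t'}=2\eta$, one of these derivatives is positive. For small $h$, either $K(P,0,2\Gamma,h)\subset B$ or $K(P',0,2\Gamma,h)\subset B'$. Lemma~\ref{lem:transport}(2) or its mirror gives $r\leq s$.

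Now let $x\neq x'$, and set
\[
e=\frac{x'-x}{|x'-x|},\qquad c_1=\frac{2(t-t')-\eta}{2|x'-x|},\qquad c_2=\frac{2(t-t')+\eta}{2|x'-x|}.
\]
After replacing $B$ and $B'$ by smaller tangent balls, $B$ has type $(-e,-c_2)$ at $P$ and $B'$ has type $(e,c_1)$ at $P'$.

Assume that $r\not\leq s$, and let $s_0=(\min\{r,s\})_\infty$. By Lemma~\ref{lem:order}, $s_0\in\Sc$ and $s_0<r$. We claim that $\qu\leq s_0$ on $B$, after shrinking $B$ once more. This is clear if $s<r$. Otherwise $r$ and $s$ are unordered, and $s_0<\min\{r,s\}$. By \eqref{balls} and Lemma~\ref{lem:envelope}, every limit of $\qu(X)$ as $X\to P$ in $B$ is a steady state below $\min\{r,s\}$, hence below $s_0$. For $X\in B$ close to $P$, we thus have $\qu(X)\leq\min\{r,s\}$, and so $\qu(X)\leq s_0$.

Since $c_1<c_2$, at least one item of Proposition~\ref{prop:law} applies to the pair $s_0<r$. Item 2 gives $r=\qu(P)\leq s_0$, which is false. Item 1 gives a steady state $s'$ with $s_0<s'\leq r$ and $s'\leq\ql(P')=s$. This contradicts the maximality of $s_0$. Hence $r\leq s$.

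\medskip\noindent
\emph{Step 3: violations of vanishing size.}
Put $s_n=\ql(P_n')$. We have
\[
\qu(P_n)\leq r+o(1),\qquad s_n\geq s-o(1),\qquad \qu(P_n)\not\leq s_n .
\]
Every limit of $s_n$ therefore lies above $s\geq r$ and touches $r$. By the strong maximum principle, $s=r$ and $s_n\to r$.

Fix $\theta>0$ with $4\sqrt N\,\theta|P-P'|\leq\eta$, and put
\[
K=K(P,V_r,\theta,h),\qquad K'=K(P',V_r,\theta,h).
\]
On $K\times K'$ we have $\Phi\leq m-\eta h+4N\theta^2h^2$. For small $h$, this product therefore contains no bad pair.

Let $\delta$ be a constant for which Lemma~\ref{lem:transport}(3) holds at $P$ and its mirror holds at $P'$. By Lemma~\ref{lem:order}(1), there is $\delta'\in(0,\delta)$ such that
\begin{equation}\label{close}
\tilde r\in\E,\quad\tilde r\leq r+\delta',\quad\tilde r\not\leq r-\delta'\qquad\Longrightarrow\qquad\|\tilde r-r\|_\infty\leq\delta .
\end{equation}
Fix $h$ so small that, in addition, $\qu\leq r+\delta'$ on $K$. Then fix $n$ so large that $\|s_n-r\|_\infty\leq\delta'$, and that $P_n$ and $P_n'$ lie in the neighborhoods provided by the lemma.

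Since $\qu(P_n)\not\leq s_n$, the lemma yields $X\in K$ for which $\tilde r=\qu(X)$ satisfies $\tilde r\not\leq s_n$. By \eqref{close}, $\|\tilde r-r\|_\infty\leq\delta$. No pair in $K\times K'$ is bad, so $\ql\geq\tilde r$ on $K'$. The mirror of the lemma now gives $s_n=\ql(P_n')\geq\tilde r$, a contradiction.
\end{proof}

\subsection{Homogenization, planar speeds, and asymptotic shapes}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
Let $q_\ell$ be the upper envelope of the family with data $\mathbf 1_{\{g(\eps x)>\ell\}}$. It is Borel by Lemma~\ref{lem:envelope}. If $u^\eps$ is prepared for $\{g>\ell\}$, then Proposition~\ref{prop:comparison} gives
\begin{equation}\label{sandwich}
q_{\ell''}\leq\ql_u\leq\qu_u\leq q_{\ell'}\qquad(\ell'<\ell<\ell'').
\end{equation}
In particular, $q_\ell$ is nonincreasing in $\ell$. The monotone function
\[
\ell\longmapsto\int_0^\infty\!\!\int_{\R^N}\!\int_{\T^N}q_\ell(t,x)(y)\,e^{-t-|x|}\,dy\,dx\,dt
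\]
has at most countably many discontinuities. At any other $\ell$, the one-sided limits $q_{\ell+}$ and $q_{\ell-}$ agree almost everywhere. By \eqref{sandwich}, $\ql_u=\qu_u=q_\ell$ outside a null set that does not depend on the family. This proves item 1.

The class of sets for which homogenization holds is invariant under translations. It is also invariant under dilations, which amount to a change of $\eps$. The sets $\{j<\kappa\}$, $\kappa>0$, are dilates of one another. The sets $\{x_N<\phi(x')+\kappa\}$, $\kappa\in\R$, are translates of one another. Item 1 applies to one member of each collection, and hence to all members. Finally, a nonempty open convex set is a translate of $\{j<1\}$ for a suitable gauge $j$.
\end{proof}

When $u^\eps=u$ does not depend on $\eps\in(0,1)$, its envelopes are invariant under the dilations $P\mapsto\kappa P$.

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
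Let $w$ be the solution with datum $\mathbf 1_{\{x\cdot e<0\}}$, and define $R_e(c)=\qu_w(1,ce)$. Its values for large $|c|$ are given by Lemma~\ref{lem:transport}(1) and its mirror. Let $u^\eps$ be prepared for $\{x\cdot e<0\}$. Comparing it with translates of $w$ by Proposition~\ref{prop:comparison}, we obtain
\[
R_e(c'')\leq\ql_u(1,ce)\leq\qu_u(1,ce)\leq R_e(c')\qquad(c'<c<c'').
\]
Thus $R_e$ is nonincreasing, and both envelopes equal $R_e(c)$ when $c$ is a continuity point.

Suppose that $t_n\to\infty$ and $x_n\cdot e/t_n\to c$. Choose $k_n\in\Z^N$ within distance $\sqrt N$ of $x_n-(x_n\cdot e)e$. Apply the preceding conclusion to the family $u(t,x+k_n)$, indexed by $\eps_n=1/t_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
Let $v$ be invading, with datum $v_0$. By comparison, $\alpha=\sup v_0$ is high. Choose $T$ such that, for all $t\geq T$,
\[
v(t,\cdot)\geq\alpha\ \text{ on }[0,1]^N,\qquad v(t,\cdot+k)\geq v_0\quad(k\in\Z^N,\ |k|_\infty\leq1).
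\]
By induction, $v(t,\cdot+k)\geq v_0$ for $|k|_\infty\leq n$ and $t\geq nT$. Hence there is $\gamma_v>0$ such that $v(t,x)\geq\alpha$ for $|x|\leq\gamma_vt$ and large $t$.

Let $u$ be any invading solution. As a constant family, it is low on $\R^N\setminus\{0\}$. Let $0<\theta<1$ and $|z|<\gamma_v(1-\theta)$. The translate of $v$ by $(1-\theta,z)$ is high on a neighborhood of $0$. Proposition~\ref{prop:comparison} at the point $(\theta,\theta y)$, together with dilation invariance, gives
\begin{equation}\label{ray}
\qu_u(1,y)\leq\ql_v(1,\theta y+z).
\end{equation}
Fix one invading $v$, and put $Q=\qu_v(1,\cdot)$ and $\gamma=\gamma_v$. Then $Q=1$ on $B_\gamma(0)$. The rest of item 1 follows from \eqref{ray} with $u=v$, from Lemma~\ref{lem:envelope}, and from Lemma~\ref{lem:transport}(1).

For any invading $u$, use \eqref{ray} with $z=0$, both as written and with $u$ and $v$ interchanged. This gives
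\[
Q(y/\theta)\leq\ql_u(1,y)\leq\qu_u(1,y)\leq Q(\theta y).
\]
Letting $\theta\to1$ proves item 2.
\end{proof}

\section{Realization of periodic monotone circuits}\label{sec:real}

We use a linearly absorbing medium that contains small balls with low ignition thresholds. The balls interact through the kernels
\[
\G_t(x)=\int_0^te^{-s}(4\pi s)^{-3/2}e^{-|x|^2/(4s)}\,ds,\qquad\G(x)=\G_\infty(x)=\frac{e^{-|x|}}{4\pi|x|}.
\]
The interaction is symmetric. Signals are given a direction by the choice of thresholds.

\subsection{Construction and firing times}

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
\emph{Step 1: a periodic set of sites.}
Place the gates periodically in $\R^3$, at mutual distances greater than $30$. Represent the edges by a periodic family of pairwise disjoint simple arcs, called wires. This is possible in three dimensions.

In coordinates centered at a gate, its outgoing wires start at the points $(1,\pm1,0)$, and its incoming wires end at the points $\frac12(-1,\pm1,0)$. Within distance $10$ of the gate, these wires follow the radial segments that extend outward from those points, and no other piece of wire is present. Choose $\eta<1/2$ smaller than the distance between any two distinct wires. On each wire, mark periodically a finite sequence of points that runs from its start to its end in steps of length at most $\eta$.

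The gates and the marked points are called \emph{sites}. Give site $i$ the radius $d_i=1/\sqrt2$ if it is a gate, $d_i=\sqrt2$ if it is the first site of a wire, and $d_i=\eta$ otherwise. We say that $i$ \emph{hears} the other sites at distance at most $d_i$. By construction:
\begin{itemize}
\item a gate hears exactly the last sites of its incoming wires, and they lie at distance $d_i$;
\item the first site of a wire hears the gate from which the wire issues, and otherwise only sites of that wire;
\item every other wire site hears its predecessor, and hears only sites of its own wire.
\end{itemize}
Put $n_i=2$ for \textsc{and} gates and $n_i=1$ for all other sites.

Dilate the configuration by a factor $\Lambda$. Let $z_i$ be the resulting positions, and $L$ the resulting period. Put $\gamma_i=\G(\Lambda d_i,0,0)$. The configuration is periodic and discrete, and $\G_1$ has Gaussian decay. We can therefore fix $\Lambda$ so large that
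\begin{equation}\label{unheard}
\sum_{j\neq i,\ j\text{ not heard by }i}\G(z_i-z_j)+\sum_{j\neq i}\G_1(z_i-z_j)<\frac{\gamma_i}{10}\qquad\text{for all }i .
\end{equation}

\medskip\noindent
\emph{Step 2: the reaction and the datum.}
For small $\rho$, let $B_i$ be the ball of radius $\rho$ about $z_i$, and let $\mathsf v$ be its volume. Let $B_i'$ be the concentric ball of volume $1.1\mathsf v$. Put $\theta_i=(n_i-\frac12)\gamma_i\mathsf v$. Choose a smooth $L\Z^3$-periodic function $\vartheta$ with
\[
\vartheta=\theta_i\ \text{ on }B_i,\qquad\theta_i\leq\vartheta\leq\tfrac12\ \text{ on }B_i',\qquad\vartheta=\tfrac12\ \text{ outside }\textstyle\bigcup_iB_i' .
\]
Let $H$ be smooth and nondecreasing, with $H=0$ exactly on $(-\infty,1]$ and $H=1$ on $[1.1,\infty)$. Choose it convex on $\{H\leq3/4\}$. Define
\[
f(x/L,u)=-u+H(u/\vartheta(x)).
\]
The quotient $H(z)/z$ increases strictly while $0<H\leq3/4$, and then stays above $1/2$ up to $z=1.1$. Also $f=-u$ for $u\leq\vartheta$, and $f=1-u$ for $u\geq1.1\vartheta$. Thus $f$ is locally bistable.

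Take
\[
u_0=\sum_{j\in\Sigma}\bigl(\G*\mathbf 1_{B_j}-\rho^3\bigr)^+ .
\]
For $j\in\Sigma$ and small $\rho$, we have $u_0\geq c\rho^2>1.1\theta_j$ on $B_j$. Hence $u_0$ is a stationary subsolution. Both $u$ and the source $J=H(u/\vartheta)$ are therefore nondecreasing in time. The function $\sum_j\G*\mathbf 1_{B_j'}=O(\rho^2)$ is a stationary supersolution above $u_0$. It follows that $u<1/2$, and that $J$ vanishes outside the balls $B_j'$.

\medskip\noindent
\emph{Step 3: firing times.}
Set $t_j=0$ for $j\in\Sigma$. For every other site, set
\[
t_j=\inf\Bigl\{t\geq0:\int_{B_j'}J(t,x)\,dx\geq\sqrt\rho\,\mathsf v\Bigr\}.
\]
Duhamel's formula gives $u(t+T)\geq\G_T*J(t)$. Since $\G_1(x)\geq c/|x|$ near $0$, we have $u(t_j+1)\geq c\rho^{5/2}>1.1\theta_j$ on $B_j$. Therefore $J=1$ on $B_j$ from time $t_j+1$ onward. This proves item 2, with $x_g=z_g$ and
\[
\beta=\int_{|x|<\rho}\G_1(x)\,dx\geq c\rho^2 .
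\]

Suppose that $x$ is at distance at least $1$ from all sites with $t_j\leq t$. A ball that has not fired carries a source bounded by $1$, of mass at most $\sqrt\rho\,\mathsf v$. It contributes $O(\rho^{7/3})$ to $u(t,x)$. All balls at a fixed positive distance from $x$, together with $u_0$, contribute $O(\rho^3)$. Hence
\begin{equation}\label{quiet}
u(t,x)=O(\rho^{7/3})<\beta .
\end{equation}

Let $i\notin\Sigma$. Suppose that $n_i$ sites heard by $i$ have fired by time $t$. For a fixed large $T$ and small $\rho$,
\[
u(t+1+T)\geq0.9\,n_i\gamma_i\mathsf v>1.1\,\theta_i\qquad\text{on }B_i .
\]
Thus $t_i\leq t+1+T$. Following the wires, we obtain $t_g\leq\hat t_g+C$.

Conversely, suppose that $t_i<\infty$. Let $t\leq t_i$ be the first time at which $u$ reaches $\theta_i$ in $\overline{B_i'}$. Before that time there is no source in $B_i'$. Suppose that fewer than $n_i$ of the sites heard by $i$ belong to $\Sigma$ or have fired by time $t-1$. Each remaining heard site has source mass at most $\sqrt\rho\,\mathsf v$ until time $t-1$, and afterward it acts only through $\G_1$. A site $j\in\Sigma$, together with its term in $u_0$, contributes at most $\G*\mathbf 1_{B_j'}$. By Duhamel's formula and \eqref{unheard}, as $\rho\to0$,
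\[
u(t,\cdot)\leq\Bigl(1.1\bigl(n_i-1+\tfrac1{10}\bigr)+o(1)\Bigr)\gamma_i\mathsf v<\theta_i\qquad\text{on }\overline{B_i'} .
\]
This is a contradiction. Hence $n_i$ of the sites heard by $i$ belong to $\Sigma$ or have fired by time $t_i-1$.

The earliest site to fire on a wire must consequently hear the gate from which that wire issues. It cannot fire before that gate. This gives $t_g\geq\hat t_g+1$ and completes item 1. Wires have bounded length, so item 3 now follows from \eqref{quiet}. None of the smallness conditions on $\rho$ depends on $\Sigma$.
\end{proof}

\subsection{Failure of the spreading speed}

\begin{proof}[Proof of Corollary~\ref{cor:nospeed}]
Let $e_1,e_2,e_3$ be the coordinate vectors. Use gates of five types, with inputs
\begin{align*}
\mathsf X(k)&\leftarrow\mathsf X(k-e_1),\qquad\qquad\mathsf Y(k)\leftarrow\mathsf Y(k-e_2),\\
\mathsf A(k)&\leftarrow\mathsf A(k+e_1-2e_2)\ \vee\ \bigl(\mathsf B(k)\wedge\mathsf X(k)\bigr),\\
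\mathsf B(k)&\leftarrow\mathsf B(k-2e_1+e_2)\ \vee\ \bigl(\mathsf A(k)\wedge\mathsf Y(k)\bigr),\\
\mathsf F(k)&\leftarrow\mathsf A(k)\ \vee\ \mathsf F(k+e_1)\ \vee\ \mathsf F(k\pm e_2)\ \vee\ \mathsf F(k\pm e_3).
\end{align*}
Inserting finitely many auxiliary gates in each cell turns this into a periodic circuit. Apply Theorem~\ref{thm:circuit} with $\Sigma=\{\mathsf X(0),\mathsf Y(0),\mathsf A(e_1)\}$. In the definition of $\varrho$, take $C$ larger than $2L+\max_i|x_{(i,0)}|$.

The $\mathsf X$ and $\mathsf Y$ gates fire along the nonnegative first and second axes. A signal is reflected back and forth between these axes. More precisely, the $\mathsf A$ and $\mathsf B$ gates that fire are, respectively, those on the half-lines
\[
(4^n,0,0)+m(-1,2,0),\qquad(0,2\cdot4^n,0)+m(2,-1,0)\qquad(n,m\geq0).
\]
On each half-line they fire in order of increasing $m$. Let $T_n$ be the firing time of $\mathsf A(4^ne_1)$. By item 1 of the theorem, $T_n$ increases with $n$, and $c4^n\leq T_n\leq C4^n$.

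Let $e$ be a unit vector with $|e-e_1|<\theta$ and $e\cdot e_3\neq0$. Far along the ray in direction $e$, only $\mathsf F$ gates and their adjacent auxiliary gates can fire. Before time $T_n$, every $\mathsf F(k)$ that has fired satisfies $k_1\leq4^{n-1}$. Hence, for large $n$,
\[
\varrho(T_n-1,e)\leq\frac{4^{n-1}L}{1-\theta}+O(1).
\]
On the other hand, $k=\lfloor4^ne\rfloor$ satisfies $k_1\leq4^n$ and $|k-4^ne_1|_1\leq3\theta4^n+3$. The gate $\mathsf F(k)$ therefore fires within time $C_1(\theta4^n+1)$ of $T_n$, where $C_1$ does not depend on $\theta$ or $n$. Thus
\[
\varrho\bigl(T_n+C_1(\theta4^n+1)+2,\,e\bigr)\geq4^nL .
\]
Since $\varrho$ is nondecreasing in $t$, these two estimates bound $\varrho(t,e)/t$ above and below by positive constants for large $t$. They also show that the ratio of its upper limit to its lower limit is at least $4(1-\theta)/(1+C_1\theta/c)$. This exceeds $1$ when $\theta$ is small.
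\end{proof}

\end{document}
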